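# $C^r$-Robust transitivity without dominated splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every torus of sufficiently large dimension carries a non-empty $C^r$-open set of topologically mixing diffeomorphisms, none of which has a dominated splitting. This holds for all large $r$, including $r=\infty$, and the perturbations need not preserve any structure. So the theorem of Bonatti, Díaz and Pujals on robust transitivity is false in high regularity. The role played by the boundary in the examples of Arroyo and Pujals is taken by an isolated invariant set whose renormalizations cancel perturbations.

## 1. Introduction

A diffeomorphism of a compact manifold $M$ is *$C^r$-robustly transitive* if it lies in the $C^r$-interior of the set of diffeomorphisms with a dense orbit. A *dominated splitting* is a non-trivial continuous invariant decomposition $TM=E\oplus F$ such that some iterate stretches each unit vector of $F_x$ at least twice as much as each unit vector of $E_x$.

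On closed manifolds and for $r=1$, the first property forces the second. This is due to Mañé [Ma2] for surfaces, to Díaz, Pujals and Ures [DPU] in dimension three, and to Bonatti, Díaz and Pujals [BDP] in general. The proofs rest on $C^1$ perturbation lemmas, and they leave open whether robust transitivity in a finer topology requires any domination.

Arroyo and Pujals [AP] found $C^2$-robustly transitive maps of surfaces with boundary whose invariant foliations meet at arbitrarily small angles. Those maps owe their robustness to the boundary, which every perturbation has to preserve. We show that robust transitivity without domination also occurs on closed manifolds.

**Theorem 1.** *There are integers $d_0$ and $r_0$ such that, for all $d\ge d_0$ and $r_0\le r\le\infty$, the space $\mathrm{Diff}^r(\mathbb T^d)$ contains a non-empty open set of diffeomorphisms which are topologically mixing and have no dominated splitting.*

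By [BDP] we obtain the following.

**Corollary 1.** *There is a non-empty $C^\infty$-open set of transitive diffeomorphisms of a closed manifold, none of which is $C^1$-robustly transitive.*

Our $d_0$ and $r_0$ are very large. The question raised in [AP] for closed surfaces and $r=2$ is not settled here.

### 1.1. A substitute for the boundary

Let $\mathbb V=\operatorname{Im}\mathbb H\otimes\mathbb H=\mathbb R^3\otimes\mathbb R^4$ and $G=SO(3)\times SO(4)\subset SL(\mathbb V)$. The next theorem provides a cocycle over an isolated invariant set which remains almost isometric after any small perturbation.

**Theorem 2.** *There are integers $n,r$, a closed ball $\mathbb B\subset\mathbb R^n$ centered at $0$, an orientation-preserving smooth diffeomorphism $\varphi$ of $\mathbb R^n$ and a smooth map $A:\mathbb R^n\to G$ such that:*

*(a) if $z,\varphi(z),\varphi^2(z)\in3\mathbb B$, then $\varphi(z)\in\operatorname{int}\mathbb B$.*

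*Moreover, given $\varepsilon>0$, every pair $(\tilde\varphi,\tilde A)$ sufficiently $C^r$-close to $(\varphi,A)$ on $4\mathbb B$, with $\tilde A$ valued in $SL(\mathbb V)$, satisfies:*

*(b) some full orbit of $\tilde\varphi$ stays in $\mathbb B$;*

*(c) for every orbit segment $z_0,\dots,z_m$ of $\tilde\varphi$ in $3\mathbb B$, the product $\tilde A(z_m)\cdots\tilde A(z_0)$ is $\varepsilon$-close to $G$.*

### 1.2. Related work

The classical non-hyperbolic examples [Ma1, BD, BV] are $C^1$-robust, hence dominated. So are those given by the recent dichotomy of Crovisier and Potrie [CP]. Tsujii and Zhang [TZ] proved that time-one maps of generic volume-preserving Anosov flows in dimension three are $C^r$-robustly mixing for large $r$. Their proof needs high regularity, but their maps are partially hyperbolic.

Several ideas below come from elsewhere.

- Systems that simulate themselves while correcting errors appear in cellular automata [Ga] and tilings [DRS].
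- Cancelling an unknown error by a fixed sequence of operations comes from quantum control [KV].
- Section 2 uses standard control theory [Ju] and the positive words of Mal'cev.
- Prescribing a renormalized iterate is in the spirit of Turaev [Tu], and our decomposition into shears is that of Andersén and Lempert [AL].
- The final transitivity argument adapts [BV] and [LP].

### 1.3. About the proofs

The map of Theorem 2 executes a periodic program. The effect of the program on a tiny box is, after rescaling, the map itself. The program is made of words along which a perturbation cancels to first order (Section 2). It is stored in a shear, which it reads and copies (Section 3). We show that all renormalizations of a nearby map stay near the model, and that their cocycles approach $G$ exponentially fast (Section 4).

In Section 5 we insert this model in an Anosov map, with $\mathbb V$ as a conformally expanded bundle. This destroys domination. Cones survive because $\mathbb H$ has no zero divisors, so that no element of $G$ can create a tangency.

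## 2. Words that cancel perturbations

A *skew product* is a map $(x,u)\mapsto(\varphi(x),A(x)u)$ of $\mathbb R^m\times SL(\mathbb V)$, where $m\ge3$. It is *compact* if $A$ takes values in $G$. A *field* is an infinitesimal skew product. It has base components $X^i$ and a fiber component $X^{\rm fib}:\mathbb R^m\to\mathfrak{sl}(\mathbb V)$.

We have $\operatorname{End}\mathbb R^3=1\oplus3\oplus5$ and $\operatorname{End}\mathbb R^4=1\oplus3\oplus3'\oplus9$. Hence $\mathfrak{sl}(\mathbb V)$ is a sum of distinct, non-trivial, absolutely irreducible $G$-modules $\mathfrak p_\mu$. Let $\mathfrak W$ be the Lie algebra of polynomial vector fields on $\mathbb R^m$, and put
$$\mathfrak L=\mathfrak W\ltimes(\mathbb R[x]\otimes\mathfrak g),\qquad \mathfrak M_\mu=\mathbb R[x]\otimes\mathfrak p_\mu .$$
The $\mathfrak L$-modules $\mathfrak W$ and $\mathfrak M_\mu$ are simple, pairwise non-isomorphic, and have only scalar endomorphisms. Indeed, differentiation takes any non-zero element to a non-zero constant, and the constants generate. Also, $\mathbb R[x]\otimes\mathfrak g$ is the only maximal submodule of $\mathfrak L$.

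We use an alphabet of *letters* $a$, labelled by the complete fields
$$V_a=\pm\partial_i,\ \ \pm x_i\partial_i,\ \ \pm x_1\partial_i,\ \ \pm x_i\partial_1,\ \ \pm x_1x_2\partial_2,\ \ \pm E,\ \ \pm x_1E,$$
where $E$ runs over an orthonormal basis of $\mathfrak g$. These fields generate $\mathfrak L$. We also allow finitely many letters with $V_a=0$, for which $-a=a$.

A *noise* is a family $X=(X_a)$ of fields, which may depend on a time $\tau$. Put $X'_a=X_a-X_{-a}$. Fix a set of indices $I_0$, and let $I_i=I_0\cup\{i\}$. The noise is *normalized* if, for every $i$,
$$\sum_{j\in I_i}x_j\,(X'_{\partial_j})^i=0,\qquad (X'_{x_i\partial_i})^i\big|_{\{x_j=0,\ j\in I_i\}}=0,\qquad \sum_E\,[E,(X'_E)^{\rm fib}]=0.\tag{1}$$
If a normalized noise has $X'_a=[V_a,v]$ with $v$ polynomial, then $v=0$. This follows from Euler's identity and the invertibility of the Casimir operator.

Let $\mathcal N$ be the space of normalized noises that are polynomial of degree at most $s$ in $x$ and in $\tau$. It splits as $\mathcal N_0\oplus\bigoplus\mathcal N_\mu$, according to base and fiber components. For a large integer $N$, put $G_a=\exp(V_a/N)$. A word $w=a_1\dots a_l$ has partial products $\phi_j=G_{a_j}\cdots G_{a_1}$ and *defect*
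$$D_w(X)=\frac1N\sum_{j=1}^l\phi_{j-1}^*X_{a_j}(j/N).$$

**Lemma 1.** *Given $s$ and $p$, there are $\tau_0,c>0$ such that the following holds for large $N$. Let $V\in\mathfrak L$ have degree at most $2$, let $\lambda$ be a linear form on $\mathcal N$ factoring through $\mathcal N_0$, and assume $|V|,|\lambda|\le c$. Fix an index $i$, a first letter, and a length $l\in[\tau_0N,(\tau_0+c)N]$. Then there is a word with this first letter and length such that, as $p$-jets at the origin,*
$$\phi_l=\exp V+O(N^{-p}),\qquad D_w(X)=\lambda(X)\partial_i+O(N^{-p}|X|)\quad\text{for all }X\in\mathcal N.$$
*On the unit ball, the $\phi_j^{\pm1}$ are bounded in every $C^k$ norm, uniformly in $N$.*

*Proof.* Let $\mathcal E=\operatorname{Hom}(\mathcal N_0,\mathfrak L)\oplus\bigoplus\operatorname{Hom}(\mathcal N_\mu,\mathfrak M_\mu)$. Let $\mathcal M$ be the manifold of pairs $(\phi,D)$, where $\phi$ is a $(p+1)$-jet at $0$ of a compact skew product and $D$ is an element of $\mathcal E$ truncated to $p$-jets. A letter acts on $\mathbb R\times\mathcal M$ as $\mathrm{id}+Z_a/N+O(N^{-2})$, where
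$$Z_a=\big(1,\ V_a\circ\phi,\ X\mapsto\phi^*X_a(\tau)\big).$$
The brackets of the $Z_a$ are computed in $(\mathbb R\partial_\tau\oplus\mathfrak L)\ltimes\mathcal E[\tau]$.

*Step 1: brackets.* The $Z_a$ generate a subalgebra that projects onto $\mathbb R\partial_\tau\oplus\mathfrak L$. Let $\mathcal K\subset\mathcal E[\tau]$ be the kernel of the projection. We claim that its values at any given time fill $\mathcal E$.

If not, they form a proper submodule. By Schur's lemma they annihilate a non-zero $X$ in some $\mathcal N_\mu$, or in $\mathcal N_0$ after projection to $\mathfrak W$. Since $\mathcal K$ is $\partial_\tau$-invariant, this holds at all times. So $\partial_\tau+V_a\mapsto X_a$ extends to a cocycle $\delta$ with values in $\mathfrak M_\mu[\tau]$ or $\mathfrak W[\tau]$. Its restriction to $\mathfrak L$ is a coboundary, as we now check.

For values in $\mathfrak M_\mu[\tau]$, Whitehead's lemma lets us assume that $\delta$ vanishes on $\mathfrak g$. Then $\delta(\mathfrak W)$ is fixed by $\mathfrak g$, hence zero. So $\delta$ commutes with $\mathfrak W$ on $\mathbb R[x]\otimes\mathfrak g$, which gives $\delta(PE)=P\delta(E)=0$.

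For values in $\mathfrak W[\tau]$, $\delta$ vanishes on the perfect ideal $\mathbb R[x]\otimes\mathfrak g$. Subtracting coboundaries, we make it vanish on the $\partial_j$, by Poincaré's lemma, and then on the Euler field. It now preserves degrees and commutes with the $\partial_j$, so it is zero by induction on the degree.

Thus $X'_a=[V_a,v]$, and (1) gives $v=0$. Then $\delta(\partial_\tau)$ is fixed by $\mathfrak L$, hence zero. So $X=0$, and the claim is proved. Since $[\mathfrak L,\mathfrak L]=\mathfrak L$ and $\mathfrak L\cdot\mathcal E=\mathcal E$, the brackets of order larger than any given number span $T\mathcal M$.

*Step 2: a loop, for noises independent of time.* A *path* follows finitely many of the fields $Z_a$ and $\frac12(Z_a+Z_{-a})$, for positive durations. Put $D_a(X)=X_a+X_{-a}$, and let $\phi$ range over the group generated by the flows of the letters. We claim that the convex cone generated by the jets of the $\phi^*D_a$ is a vector space.

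If not, some linear form $\chi$ is non-negative and non-zero on this cone. Let
$$\mathcal C=\{D\in\mathcal E:\ \chi(\phi^*D)\ge0\text{ for all }\phi\}.$$
Then $\mathcal C\cap-\mathcal C$ is a submodule, and in the quotient $\mathcal C$ is a non-zero cone containing no line. This cone is invariant under translations and under $SO(m)\times G$. Translate one of its elements along each axis in turn, and take each time the leading coefficient of the resulting polynomial. This gives a non-zero translation-invariant element of the cone. Its average over $SO(m)\times G$ is also non-zero. But neither $\mathfrak W$ nor $\mathfrak M_\mu$ has a non-zero vector fixed by both groups, a contradiction.

By Step 1 and Krener's theorem [Ju], there is a path whose endpoint is a submersive function of its durations. Follow it and then retrace it with the opposite letters. Next make round trips to finitely many $\phi_j$ such that the $\phi_j^*D_{a_j}$ positively span the vector space above. The defect of all these round trips lies in that space. We cancel it by following $\frac12(Z_{a_j}+Z_{-a_j})$ at $\phi_j$ for suitable times. The resulting path ends at $(\mathrm{id},0)$, and its endpoint map is a submersion even with the total duration fixed.

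*Step 3: dependence on time.* By Step 2 there is a smooth family of paths of fixed duration, with trivial final jet and any small defect $\xi$. Concatenate $J$ of them. Up to a constant factor, the defect on the noises $\tau^iX$ is $\sum_j(j/J)^i\xi_j+O(1)$.

Take $\xi_j=P(j/J)/J$, with $P$ a polynomial of degree $s$. As $J\to\infty$, the sums tend to the Hilbert matrix applied to $P$. The remainder stays bounded, and its derivative in $P$ is $O(1/J)$. So for large $J$ there is a regular zero. Varying also the jet of the last piece, we obtain the conclusion of Step 2 for all of $\mathcal N$.

*Step 4: words.* Rounding durations gives words that reach any nearby target within $O(1/N)$, with the prescribed length and first letter. We improve the precision as follows.

Use the blocks $a^j$, and put $\delta=j/N$. For each iterated bracket $B$ of order $i\ge2$, there are words $u,u'$ in the same blocks whose actions differ by $\delta^iB+O(\delta^{i+1})$. For $i=2$ take $(ab,ba)$. For the inductive step, let $Z_u$ be the sum of the fields of the blocks of $u$. The pairs $(uau',u'au)$ and $(u'u,uu')$ give the brackets of $B$ with $Z_a+Z_u$ and with $-Z_u$, and we concatenate them.

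Choose a basis $B_\iota$ of $T\mathcal M$ at the endpoint, made of brackets of orders $i_\iota\ge p+2$. Put $\theta=1/(2\max i_\iota)$. For each $\varepsilon=N^{-1-\theta},N^{-1-2\theta},\dots,N^{-p-1}$ and each $\iota$, choose $j$ with $\delta^{i_\iota}\sim\varepsilon$. Append $cN^\theta$ copies of $uu'$, with $c$ now a large constant.

The appended part has length $O(N^{1-\theta})$, so it can be compensated in the durations before rounding. Replacing one copy of $uu'$ by $uu$ or $u'u'$ preserves the length and moves the endpoint by $\pm\varepsilon(B_\iota+o(1))$. Such replacements reduce an error $O(\varepsilon N^\theta)$ to $O(\varepsilon)$. We perform them for each $\varepsilon$ in turn. The last assertion holds because the words follow a compact family of paths. ∎

## 3. The local model

### 3.1. Constants and coordinates

Choose integers $k\ll s\ll b\ll r\ll Q\ll p$, each large in terms of the previous ones, and then constants $R\ll K$. The last parameter is a small $\rho$ with $1/\rho\in\mathbb N$. Put
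$$N=\rho^{-2},\quad\sigma=\rho^2,\quad h=\rho^{11/2},\quad L=\rho^{-1000},\quad\ell=L^{-2},\quad\eta=L^{-b}.$$
In exponents, $C$ denotes an absolute constant. Constants in $O(\cdot)$ may depend on everything except $\rho$. An error is *negligible* if it is $O(L^{-Q})$ in $C^r$.

The base has coordinates $(Y,z)\in\mathbb C\times\mathbb R^{n-2}$, and we use the maximum norm for $z$. The vector $z$ consists of:

- $x=(x_1,x_2)$, and $\alpha,\beta\in\mathbb C^{10}$;
- six *special* coordinates: the *counter* $t=(t_1,t_2)$ and two pairs $y^1=(y_1,y_2)$, $y^2=(y_3,y_4)$;
- a block $U$ of $28$ coordinates and a block $W$ of $k+20$ coordinates.

The renormalization chart will be $\Lambda(Y,z)=p_*+(\eta Y,\ell\pi z)$, where $\pi$ permutes the coordinates. We call the coordinates in the source of $\Lambda$ *data*, and those in its target *registers*. Choose $\pi$ so that:

- the data $x$, $\alpha$ and the special data are held in the registers $U$;
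- the special registers hold data from $W$.

Let $U_0\subset U$ be the six registers that hold the special data.

An *elementary map* is the time-one map of $\phi\,\partial_i$, $\phi\,z_i\partial_i$ or $\phi E$, where $z_i$ may also be a real coordinate of $Y$. Here $\phi$ depends on at most $k+3$ coordinates, other than $z_i$. It is constant outside a compact set of these coordinates, and bounded in every $C^j$ uniformly in $\rho$.

### 3.2. The map

The model is the compact skew product
$$f=F\circ S,\qquad F=H\circ\Pi,\qquad S(Y,z)=(Y+\Psi(z),z),$$
where $H$ and $\Pi$ are products of $O(1)$ elementary maps. The map $H$ is a finite automaton whose state is the position of $Y$. The function $\Psi$ is its memory, and $\Pi$ expels the orbits that misbehave.

**Tables.** Fix finitely many *digits* $d\in\mathbb C$ of the same large modulus, with well separated arguments, real parts and imaginary parts. The function $\Psi$ takes values in the star $\bigcup[0,d]$. It is a sum of *tables* with disjoint supports, located near distinct values of $t_1\in[0,1]$. To consult a table one translates $t_1$ to its location, and back afterwards. We omit these translations from the notation.

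**Passes and readings.** A *pass* consists of an entry point $c\in\mathbb C$, an exit point $c'\in\mathbb C$ and an operation. On $\{|Y-c|\le9,\ |z|\le9\}$, the map $H$ replaces $Y$ by $i(Y-c)$, applies the operation, and adds $c'$ to $Y$. Thus operations act on the *centered* value of $Y$.

Let $\Gamma\subset G$ be the product of the rotation groups of the cubes in $\mathbb R^3$ and $\mathbb R^4$. It is absolutely irreducible on $\mathbb V$. A *reading* of $d$, a digit or zero, is a chain of $4|\Gamma|$ passes in which each entry point is the preceding exit point plus $d$. Its operations act only on the fiber, so that each element of $\Gamma$ is the accumulated frame during four passes. The exception is the last operation, which restores the frame and may then do something else. We require that the entry points of every reading satisfy
$$\sum_j i^jc_j=0.\tag{2}$$
If $\Psi(z)$ is only near $d$, a reading still restores the centered $Y$, because $\sum i^j=0$.

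A *branching* is a family of readings of distinct digits that start from the same exit point. A *merging* is such a family with a common last pass. Branchings and mergings on different tables use different digits.

**Steps.** The automaton repeats the following *step*.

1. Branch on table 1, whose digits name a direction $e\in\{\pm e_1,\pm e_2\}$, and apply $\mathsf t_e:t\mapsto t+he$.
2. Merge on table 2, whose digits also name the directions.
3. Branch on table 3, whose digits name the letters, and execute the letter.
4. Merge on table 3.

The letters are those of Section 2 for all $n$ coordinates, executed by $G_a$ in the centered variable $(Y,z)/\rho$. We add an idle letter $0$, two tests $T_1,T_2$, and a letter $*$.

The test $T_1$ is a sequence of readings of zero, each on its own table. The first is made with $x$ unchanged. For the second, $y^2$ is added to $x$, and it is subtracted afterwards. For each of the others, one remaining real coordinate outside $y^1$ is added to $x_1$ in the same way. This includes the two coordinates of the centered $Y$. The test $T_2$ is obtained by exchanging $y^1$ and $y^2$.

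**The letter $*$.** Take distinct primes $L_1,\dots,L_{10}\in[L,2L]$, and put
$$\mathsf r(\alpha)_j=e^{2\pi i/L_j}(\alpha_j+\tfrac12)-\tfrac12 .$$
The orbit of $0$ is $1/L$-separated and has period $B=\prod L_j$. One table, the *tape*, depends on $\alpha$. It can be consulted at $\beta$ by applying $(\alpha,\beta)\mapsto(\beta,-\alpha)$ and undoing this afterwards.

Let $M=100R^2$. The digits of the tape name a start mark, an end mark, a blank, and these instructions:

- $Y\mapsto e^{\pm i\phi/M}Y$, where $\phi$ is the register holding one of the data $t_1,t_2,x_1,x_2$, or the squared Euclidean norm of the registers holding $\alpha$;
- $Y\mapsto Y+\eta\,i^lL^{-j}d'$, for $0\le l\le3$ and $0\le j\le2Q$;
- $Y\mapsto Y+\eta\,i^lL^{-j}$ if $d'$ is the start mark, and nothing otherwise.

Here $d'$ is the digit at $\beta$. A *tick* is the following sequence.

1. Branch on the tape at $\alpha$ and then at $\beta$, obtaining $d$ and $d'$.
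2. Execute the instruction $d$, if it is one, and merge at $\beta$.
3. If $d$ is the end mark, apply $\mathsf r$ to the register $\beta$ and $\mathsf r^{-1}$ to the data $\alpha$, held at scale $\ell$.
4. Merge at $\alpha$, and apply $\mathsf r$ to the register $\alpha$.

The letter $*$ enters this loop just after the reading of two start marks, and leaves it when they are read again.

**Existence of $H$.** Choose the entry points large and generic, subject to (2) and to the constraints imposed by branchings. Then their real parts are well separated, as are their imaginary parts, and the same holds for the exit points. Also, the only entry points within distance $20$ of $c'+\bigcup[0,d]$ are the successors of $c'$.

Each operation, and each quarter turn about an entry point, is a product of elementary maps on the required box. We cut off each factor in a coordinate of $Y$ that it does not change. A horizontal and a vertical shear then carry the entry points to the exit points. This defines $H$. On bounded sets it changes each $y_j$ by $o(1)$.

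**The guard $\Pi$.** Fix smooth functions with values in $[0,1]$ as follows. The function $\omega$ is $0$ on $[-2,2]$ and $1$ outside $(-3,3)$. For $j=1,2$, the function $\omega_j(Y)$ is $0$ within distance $1$ of the entry points of $T_j$, and within distance $3$ of the other entry points. It is $1$ outside the corresponding discs of radii $2$ and $4$.

A *round* applies each of the following shears $K$ times in succession:

- add $\omega(y_2)$ to $y_1$, add $\omega(y_1)$ to $y_2$, and likewise within $y^2$;
- add $\omega(z_i)$ to $y_1$, for each coordinate $z_i$ outside the two pairs;
- add $\omega_1(Y)$ to $y_1$, and add $\omega_2(Y)$ to $y_3$.

The map $\Pi$ consists of two rounds. We call its increments *kicks*.

Let $\mathcal B_c$ be the set where $|z|<c$ and $Y$ is at distance less than $c$ from an entry point. No coordinate decreases under $\Pi$. Taking lower bounds from the first round and upper bounds from the second, we get:

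(G) If no $y_j$ increases by $K/2$ or more, then the point between the two rounds lies in $\mathcal B_4$.

Put $D=\mathcal B_5\cap\Pi^{-1}\mathcal B_5$. Let $D_0\subset D$ be the set where $|z|<2$ and $Y$ is within distance $1$ of an entry point. Define $D_1\subset D_0$ in the same way, with the bounds $3/2$ and $1/2$. On $D_0$ we have $\Pi=\mathrm{id}$.

### 3.3. The program

The program is a cyclic list of steps. It consists of one step with the letter $*$, followed by words given by Lemma 1, with $I_0$ the set of non-special coordinates. Each word has a single direction $e$.

In each word some special registers are *parked*, meaning that Lemma 1 is applied without them. The other registers are *controlled*. The words begin alternately with $T_1$ and $T_2$. A word beginning with $T_j$ has $y^j$ parked and the other pair controlled. The moving coordinate of the counter is always parked. The other one may be controlled when the counter runs along a coordinate axis.

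Data are normally held at scale $\sigma$, but a parked counter register holds its datum at scale $O(\ell)$. On registers of size $O(\sigma)$, a word equals its target $\exp V$ up to $O(\rho^{p})$. We can therefore translate, rescale and rotate the controlled data. We can also apply to data at scale $\sigma$ any bounded element of $\mathfrak L$ of degree at most two, for unit time, using $O(1/\rho)$ words.

**Lemma 2.** *An elementary map can be applied to data of size at most $3R$, with negligible error, using at most $\rho^{-2}$ words. The intermediate maps and their inverses have derivatives of order $j$ bounded by $O(L^{j/r})$. The intermediate data are bounded in terms of the initial data and the map, independently of $R$.*

*Proof.* Expand $\phi$ in a Fourier series of period $M$, and keep the frequencies $|\xi|\le L^{1/r}$. The remainder is smaller than any power of $L$. Let $a\in\mathbb C$ be a pair of data coordinates not involved in the map. Multiplying $a$ by $e^{-i\xi\cdot z}$, adding a constant, and multiplying back adds one Fourier term to $a$. So we can perform $a\mapsto a+\phi$, using $O(L^{(k+4)/r}/\rho)$ words.

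The desired map is the commutator of this shear with the time-one map of $(\operatorname{Re}a)\partial_i$, $(\operatorname{Re}a)z_i\partial_i$ or $(\operatorname{Re}a)E$. The last assertion holds because the sum of the moduli of the Fourier coefficients is bounded independently of the period. ∎

The parts of the program are these:

- (P0) the letter $*$, which will apply $S$ to the data;
- (P1) rescale the data from the scales of $\Lambda$ to the normal ones;
- (P2) a correction block, described in 4.1, whose effect is the identity;
- (P3) apply $\Pi$ and then $H$, factor by factor;
- (P4) return to the scales of $\Lambda$.

We impose one rule. *While a factor is being applied, the special registers hold data from $W$ that are not involved in it.* When necessary, we exchange the content $w$ of a special register with another $w'\in W$ by a quarter turn, and undo this later. During the turn the register holds $w\cos\vartheta+w'\sin\vartheta$, with $0\le\vartheta\le\pi/2$. No exchange is made between the $K$ repetitions of a shear of $\Pi$.

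The counter follows an embedded closed rectilinear curve of diameter $O(\rho^{1/2})$. This curve zigzags outwards between the two positive axes, running outwards along each of them as many times as needed, and then returns from the outside. Each side has of the order of $\rho^{-5}$ steps, and the $O(1)$ tasks above need $O(\rho^{-4})$ steps in all. We fill the rest with words whose target is the identity. The freedom of length in Lemma 1 lets us close the curve with an even number of words. Near the corners both counter registers are parked.

Each position of the counter has a *cell*, given by a bump function. It equals $1$ within distance $h/100$ and is supported within distance $h/10$. In the direction of a controlled counter register, both distances are of the order of $\rho^{3/4}$ instead. Tables 1, 2 and 3 are sums of these bumps, multiplied by the digits of the outgoing direction, the incoming direction and the letter.

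The test tables vanish except near the first cell of each word. There they take values in $[0,d_*]$, for a further digit $d_*$.

- They are $0$ if $|x|\le R\sigma/2$ and the parked counter registers are within $h/400$ of the center.
- They are $d_*$ on the support of the cell if $|x|\ge R\sigma$, or if a parked counter register is farther than $h/200$ from the center.

For the reading in which a parked counter register is added to $x_1$, the table is zero at that cell.

Take a ball containing $S^{-1}\mathcal B_6$, $\mathcal B_6$, $H\mathcal B_6$ and $SH\mathcal B_6$. Its radius can be chosen independently of $R$ and $K$. We choose $R$ so that the data stay below $R/4$ when (P2), $H$, or one factor of $\Pi$ is applied to a point of this ball.

### 3.4. Self-reproduction

Let $\Psi_0(t,x)$ be the sum of the tables defined so far. The tape is
$$\sum_{j=0}^{B-1}d_j\,\chi(t_1,\mathsf r^{-j}\alpha),\qquad\chi(t_1,\alpha)=\chi_1(t_1)\,\chi_2(100L^2|\alpha|^2),$$
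where $|\alpha|$ is the Euclidean norm. The $\chi_i$ are fixed bump functions with plateaus, and $\chi_2$ is supported in $[-1,1]$. The only marks are the start mark $d_0$ and the end mark $d_{B-1}$.

Expand $\Psi_0$ in a Fourier series in $(t,x)$, and $\chi$ in a Fourier series in $(t_1,|\alpha|^2)$, with period $2\pi M$ and after a fixed cutoff outside the ball of radius $R$. Keep the frequencies up to $L^{2+1/50}$ in $|\alpha|^2$, and up to $L^{1/50}$ in the other variables. The errors are negligible.

As in Lemma 2, one term is added to the datum $Y$ by rotating, adding a constant and rotating back. With the constant written in base $L$, this takes $O(L^{2+1/50}\ell^{-2})$ instructions. So $O(L^9)<B$ instructions suffice to add
$$d'\chi(t_1,\alpha)+\mathbf 1_{\{d'=d_0\}}\Psi_0(t,x)$$
to $Y$. These instructions, padded with blanks, are the digits $d_1,\dots,d_{B-2}$. We reserve a fixed space for each frequency, so that *the positions of the rotation instructions do not depend on the coefficients*.

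During the letter $*$ this list is executed once for each position $\beta=\mathsf r^j0$. At that time $d'=d_j$, and the datum $\alpha$ has been replaced by $\mathsf r^{-j}\alpha$. The total amount added to $Y$ is therefore $\Psi$. This completes the definition of $f$.

Let $p_*$ be the base point at the beginning of (P0), and let $q\le L^C$ be the number of passes in the program. Put $\psi_j=Sf^j\Lambda S^{-1}$ for $0\le j<q$.

**Proposition 1.** *Near $\overline D$ we have $\Lambda^{-1}f^q\Lambda S^{-1}=F$, up to a negligible error. The $\psi_j$ take values in $D_1$, at points where $\Psi$ is locally constant. For $i\le r$,*
$$\|\psi_j^*X\|_{C^i}\le L^{Cb}\big(\rho^i\|X\|_{C^i(D_1)}+L^{Ci}\|X\|_{C^0(D_1)}\big).\tag{3}$$

*Proof.* Only (3) is not part of the construction. During the words, $\psi_j$ is the composition of three maps: an intermediate map as in Lemma 2, a scaling with factors between $L^{-Cb}$ and $\sigma$, and a map that is bounded in the variable $(Y,z)/\rho$.

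During (P0), the derivatives of $\psi_j$ of order $i\ge1$ are $O(\rho L^{C(i-1)})$, and those of $(D\psi_j)^{-1}$ are $O(L^{Cb+Ci})$. In both cases (3) follows from the chain rule and interpolation. ∎

## 4. $C^r$-robust properties of the local model

Write a perturbation of $f$ as $g=F\circ(\mathrm{id}+X)\circ S$, with $X$ a field on $D$. On the fiber, $\mathrm{id}+X$ means multiplication by $\exp X^\perp\exp X^{\mathfrak g}$, according to $\mathfrak{sl}(\mathbb V)=\mathfrak g^\perp\oplus\mathfrak g$. Let $\|\cdot\|_j$ be the $C^j$ norm on $D$.

We shall choose a field $\zeta$, linear in $X$, and put $\Lambda_X=\Lambda\circ(\mathrm{id}+\zeta)$. The *renormalization* $\mathcal RX$ is defined by
$$\Lambda_X^{-1}g^q\Lambda_X=F\circ(\mathrm{id}+\mathcal RX)\circ S .$$
Up to negligible terms, its linear part is
$$\mathcal LX=\sum_{j<q}\psi_j^*X+S_*\zeta-F^*\zeta .$$

### 4.1. The linear part

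We use four spaces of fields.

- $\mathcal H$ consists of the fields with $z$-component zero, $Y$-component $\nu(z)+\mu(z)\overline Y$, and fiber component depending only on $z$.
- $\mathcal P$ consists of the fields with $z$-component $\xi(z)$, $Y$-component $\lambda(z)Y$ and fiber component zero, where $\xi$ and the complex-valued $\lambda$ are polynomials of degree at most $k$.
- $\mathcal P_0\subset\mathcal P$ consists of the fields whose special components vanish.
- $\mathcal W$ consists of the fields whose special components and $U_0$-components vanish.

**Lemma 3.** *We can choose $\zeta$ and (P2) so that $\mathcal L$ vanishes on $\mathcal H$ and the following holds, with $J=L^{C+k/10}$. Let $s\le j\le s+6$ and $\|X\|_{C^{j+2}(D_1)}\le1$. Modulo $\mathcal H$, and up to $O(J\ell^k)$ in $C^j(D_0)$, the field $\mathcal LX$:*

1. *belongs to $\mathcal P+\mathcal W$;*
2. *belongs to $\mathcal W$ if $X\in\mathcal P$;*
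3. *belongs to $\mathcal P_0$ if $X\in\mathcal W$;*
4. *vanishes if $X\in\mathcal P_0$.*

*The terms in $\mathcal P$ and $\mathcal W$ have norm $O(J)$.*

*Proof. The space $\mathcal H$.* During a reading, $z$ is constant and $Y=c_j+i^jy$, where $y$ is the centered value. A field of $\mathcal H$ contributes
$$\sum_ji^{-j}\big(\nu+\mu\overline{c_j}+\mu\,i^{-j}\overline y\big)=0$$
to the $Y$-component, by (2). Its fiber component is averaged over $\Gamma$, which gives zero. So $\mathcal H$ cancels in every reading. The field $\zeta$ will depend only on sums over readings, so $\mathcal L\mathcal H=0$.

*The words.* Sum the contributions of the passes of one step, and express them in the centered coordinates just before the letter acts. The result has the form $X_a+X_e$, where the first term depends only on the letter and the second only on the direction. Since $\Psi$ is locally constant along the orbit, these fields are given by the same formulas at every step. They are defined on a fixed neighborhood of the origin, with $C^{j+2}$ norm $O(1)$.

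There is a polynomial field $v$ of degree at most $s$ and norm $O(\rho^{-3})$, linear in $X$, such that the Taylor polynomials of degree less than $s$ of
$$\tilde X_{a,e}=X_a+X_e-G_a^*v+(\mathsf t_e)_*v$$
satisfy (1). Indeed, on the ideal generated by the variables of $I_i$, the first condition asks us to invert the Euler operator plus an operator that lowers degrees. The second condition fixes the rest of $v^i$. The third asks us to invert a small perturbation of the Casimir operator. For a coordinate $z_i$, the component $v^i$ depends only on $X^i$.

The terms in $v$ telescope. They leave $F^*\Lambda^*v$ at the end of (P4) and one term at the end of (P0). We include $\Lambda^*v$ in $\zeta$, which moves the first term to the beginning of (P0).

Along a word the counter is an affine function of time, and the parked data are parameters. Lemma 1 therefore cancels the Taylor polynomials of the controlled and fiber components of $\tilde X$. We use it with $\lambda=0$, except in (P2). All points are within $O(\rho^{1/2})$ of the origin, so the Taylor remainders contribute $O(J\rho^{s/2})=O(J\ell^k)$.

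There is one exception to this bound. In (P1) and (P4) the datum $Y$ is held at scales $\eta'$ as small as $\eta$, and a remainder $Z$ contributes $Z^Y(\eta'Y,z)/\eta'$. This is a function of $z$ alone, plus a term that obeys the bound. In (P1) the function of $z$ lies in $\mathcal H$. In (P4) we add it to $\zeta$, which again leaves an element of $\mathcal H$. This completes the definition of $\zeta$.

It remains to consider the parked components, which contribute $O(J)$. By the rule in 3.3, they give fields along the data $W$, inserted between factors. On $D_0$, an operation that reads $W$ writes only on $x$ or $W$. So their pullbacks to $D_0$ lie in $\mathcal W$. If the special components of $X$ vanish, then the parked components vanish too.

*The letter $*$.* During (P0), the data are transformed by maps of the form
$$(Y,z)\mapsto\big(e^{i\vartheta(z)}Y+c(z),\ \mathsf a(z)\big).$$
Here $\mathsf a$ is a rigid motion of $\alpha$, $\vartheta$ is a quadratic polynomial of norm at most $L^C$, and $\|c\|_{C^i}\le L^{C(i+1)}$.

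Expand $X$ in the small quantity $\eta Y$. Up to $O(\eta L^{Cs})=O(\ell^k)$, the pulled back $z$-component $\xi$ and the fiber component are independent of $Y$. The $Y$-component is real affine in $Y$, and its complex linear coefficient is $\partial_YX^Y-i\,d\vartheta(\xi)$. Its other terms lie in $\mathcal H$.

Now expand in $\ell z$. Modulo $\mathcal H$ and the allowed error, we obtain an element $\mathcal TX\in\mathcal P$ whose coefficients of degree $i$ are $O(L^C\ell^i)$. We include in $\mathcal TX$ the two terms coming from $v$, which have the same form.

The components of $\mathcal TX$ along the special data come only from the $U_0$-components of $X$. Its components along the six data held in special registers come only from the special components of $X$, and they form a field of $\mathcal W$. Let $\mathcal T'X$ be $\mathcal TX$ without these six components. It depends only on the non-special components of $X$.

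For $X\in\mathcal P$, the field $\mathcal TX$ depends only on the motion of $z$ and on the positions of the rotation instructions. Thus *the restriction of $\mathcal T'$ to $\mathcal P$ is independent of the words of the program*. We may use it to define (P2).

*Measuring a coefficient.* Let $X\in\mathcal P$. The noise $P=\tilde X_{0,e_1}$ of the idle letter is a polynomial of degree at most $k+2$. Up to $O(h\rho^{-3})=o(1)$, its $z$-components and its linear coefficient in $Y$ are sums of translates of those of $X$. Such a sum is a triangular invertible operator on polynomials. So the non-special components of $X$ are bounded linear functions of the corresponding components of $P$.

Let $\lambda$ be a linear form in these components, of norm at most $L^C$, and let $a$ be a real data coordinate. We construct a block of words that acts as the identity and contributes $\lambda(X)\partial_a$.

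Use words running along the first axis, with $t_1$ and $y^1$ parked. The form in Lemma 1 has access to all Taylor coefficients of $P$ in the controlled variables and, through time, in $t_1$. Repeat the word with $y^1$ translated to the points of a grid of size $\sigma$. By interpolation we have access to all coefficients of $P(\cdot+\ell w)$, where $w$ denotes the parked data. Repeat this with the parked data at the scales $\iota\ell$, for $\iota=1,\dots,k+3$, and extrapolate to $\iota=0$.

This expresses $\lambda$ as a sum of $O(1)$ accessible forms, each of norm $O(\rho^{-10k}|\lambda|)$. We shrink the scale of $a$ beforehand by the factor $L^{-C}\rho^{10k}$, and restore it afterwards. The forms required of Lemma 1 are then small.

For a general $X$, the same block contributes $\tilde\lambda(\ell w)\partial_a$. Here $\tilde\lambda$ is a polynomial with coefficients $O(L^C\rho^{-10k}|\lambda|)$. It vanishes if the measured components of $X$ vanish.

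*The correction block.* On $\mathcal P$, write $\mathcal T'X=\sum\lambda_Z(X)Z$ as a sum of monomial fields. The fields $z^\gamma Y\partial_Y$ and $iz^\gamma Y\partial_Y$ are complete.

Any other monomial has the form $P\,z_i^j\partial_i$, with $P$ independent of $z_i$. Take a coordinate $w\in W$ that does not occur in it. In the plane $(z_i,w)$, the field $z_i^j\partial_i$ is a sum of fields of the forms $\xi_1^j\partial_{\xi_2}$ and $\xi_1^{j-1}\xi_2\partial_{\xi_2}$, in suitable linear coordinates. Indeed, their span is $GL_2$-invariant and contains both irreducible components of the homogeneous fields of degree $j$.

So we may assume that each $Z\in\mathcal P$ is complete, and that $|\lambda_Z|\le L^C\ell^{\deg Z}$. We may also assume that $Z$ has special components only if $\lambda_Z$ involves only $U_0$-components.

Take $a\in W$ not occurring in $Z$, and let $\Phi$ be the time-one map of $aZ$. Then $\Phi^*\partial_a=\partial_a-Z$. On $\mathcal B_6$, $\Phi$ agrees with a product of elementary maps, which we use in its place. Execute
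$$\Phi,\qquad\text{the block for }\lambda_Z,\qquad\Phi^{-1},\qquad\text{the block for }-\lambda_Z .$$
Throughout this sequence, the special registers hold data not involved in it. The block (P2) consists of these sequences, one for each $Z$.

For $X\in\mathcal P$, (P2) contributes $-\mathcal T'X$. For general $X$, it contributes an element of $\mathcal P$ of norm $O(J)$, plus terms of degree above $k$, which are $O(J\ell^k)$. For $X\in\mathcal W$, its contribution has no special components.

Adding the contributions of the parked registers, of $\mathcal T$ and of (P2) gives the four assertions. ∎

### 4.2. Renormalization

**Proposition 2.** *If $\|X\|_r$ is small enough, then $\|\mathcal R^jX\|_r\le L^{-Q/5}$ for all $j\ge0$. Moreover, $\|(\mathcal R^jX)^\perp\|_r\le L^{Cr}2^{-j/4}\|X^\perp\|_r$.*

*Proof.* Assume $\|X\|_r\le L^{-Q/5}$, and let $|X|$ be the distance from $X$ to $\mathcal H$ in $C^s(D_0)$. The map $\mathrm{id}+\mathcal RX$ is the composition of the maps $\psi_j^{-1}(\mathrm{id}+X)\psi_j$, two maps coming from $\zeta$, and the negligible error of Proposition 1.

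All these maps are so close to the identity that the $C^r$ distance of their composition from the identity is at most twice the sum of their distances. In $C^s$, the composition agrees with the sum up to quadratic terms. With (3) this gives
$$\|\mathcal RX\|_r\le L^{-1}\|X\|_r+L^{C_0r}\|X\|_s+O(L^{-Q}),\tag{4}$$
$$\|\mathcal RX-\mathcal LX\|_s\le L^{Cbr}\|X\|_r^2+O(L^{-Q}),\qquad\|\mathcal LX\|_s\le L^{Cb}|X|,\tag{5}$$
where $C_0$ is absolute. We used that $L^{Cb}\rho^r\le L^{-2}$.

Lemma 3 gives the chain
$$\text{all fields}\ \to\ \mathcal P+\mathcal W\ \to\ \mathcal W+\mathcal P_0\ \to\ \mathcal P_0\ \to\ 0 .$$
Hence $|\mathcal L^4X|$ is at most $O(J^4\ell^k)\le L^{-k}$ times the distance from $X$ to $\mathcal H$ in $C^{s+8}(D_1)$. Convolution preserves $\mathcal H$. Smoothing at scale $\delta$, with a kernel whose moments of orders $1,\dots,r$ vanish, we get
$$|\mathcal L^4X|\le L^{-k}\,O\big(\delta^{-8}|X|+\delta^{r-s-8}\|X\|_r\big).\tag{6}$$
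Put $C_1=C_0+2$, $\delta=L^{-2C_1}$, and
$$\|X\|_*=|X|+L^{-r}\|X\|_s+L^{-C_1r}\|X\|_r .$$
Since $k\gg C_1$, $r\gg b$ and $Q\gg br$, the estimates (4), (5) and (6) give
$$\|\mathcal R^4X\|_*\le\tfrac12\|X\|_*+L^{-Q/2}\qquad\text{whenever }\|X\|_*\le L^{-Q/4}.$$
This proves the first assertion.

The maps $F$, $S$, $\psi_j$ and the error in Proposition 1 are compact skew products. Conjugation by such maps preserves $\mathfrak g^\perp$, and $\zeta^\perp$ depends only on $X^\perp$. So every term of $(\mathcal RX)^\perp$ contains a factor $X^\perp$. It follows that (4) and (5) hold for the $\perp$-components without the terms $O(L^{-Q})$, and with $L^{-Q/5}\|X^\perp\|_r$ in place of $\|X\|_r^2$. Thus $\|(\mathcal R^4X)^\perp\|_*\le\frac12\|X^\perp\|_*$. ∎

### 4.3. The orbits that stay

An orbit segment of $g$ is *admissible* if its image under $S$ lies in $D$.

**Lemma 4.** *Let $\|X\|_r\le L^{-Q/5}$. After deleting at most $10q$ points at each end, an admissible segment of $g$ is a concatenation of segments of length $q$ starting at points $\Lambda_X(p_i)$, where $(p_i)$ is an admissible segment of the renormalized map.*

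*Proof.* The perturbation and the negligible errors affect the estimates below only by $o(1)$, and we ignore them.

*The orbit follows the program.* At each pass $Y$ is near an entry point. By the choice of these points, the orbit follows the automaton. At a reading of a digit, $z$ lies in the support of a bump carrying that digit. At a reading of zero, $\Psi\ne d_*$.

A step moves the counter by $he$, and by $O(1/N)$ in a controlled direction. So the only cell it can reach is the next one. During the letter $*$, the registers $\alpha$ and $\beta$ move through the bumps of the tape in order, so the loop ends within $B^2$ ticks.

*The registers are small.* Consider a word beginning with $T_1$. The test shows that the controlled registers have size at most $2R\sigma$, and that the parked counter registers lie well inside the plateaus. So during this word only $y^1$ can be kicked, and $y^1$ affects no other register. The word acts on the controlled registers as prescribed.

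The pair $y^1$ was controlled in the preceding word, is tested in the following one, and can only increase in between. So it also has size at most $3R\sigma$ throughout. The same holds for $y^2$, and for both pairs across the letter $*$.

Consequently, after the first few words, all data held at scale $\sigma$ have size at most $3R$, and each factor is applied correctly. Kicks on registers may still occur, in tests and during $*$. By the rule in 3.3, their only effect is to increase data of $W$ that are not in use. No such kick occurs while all data are below $R/4$.

*The data are small.* Consider the application of $\Pi$ in (P3). The data $y_j$ are bounded by $3R\ll K$, and no datum decreases from one factor to the next. So the argument for (G) applies. In every cycle, the data between the two rounds lie in $\mathcal B_4$.

Between two such instants, the data $y_j$ are changed only by $\Pi$, which does not decrease them, and by $o(1)$ under $H$. So they stay in $[-4,4]$ during both rounds. Start from one such instant. By the choice of $R$ and induction on the factors, all data stay below $R/4$ until the next one. Hence no register is kicked, and the data evolve by $f$. Before and after each application of $\Pi$ they lie well inside $\mathcal B_5$. This is the assertion. ∎

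*Proof of Theorem 2.* Let $(\varphi,A)=f$, and let $\mathbb B$ have radius $K/100$. If $z$ and $\varphi(z)$ lie in $3\mathbb B$, then (G) applies at $z$. For three consecutive points in $3\mathbb B$, the first application of (G) bounds the $y_j$ of the middle point from below. The second bounds them from above, and bounds its other coordinates. This gives (a). It also shows that a segment of $g$ in $3\mathbb B$ becomes admissible after deleting its first point and its last two.

By Proposition 1, an admissible segment of length $m$ for $\mathcal RX$ gives one of length $qm$ for $X$. By Proposition 2 there are therefore arbitrarily long admissible segments, and (b) follows by compactness.

For (c), apply Lemma 4 repeatedly until the segment is exhausted. The product of the cocycle becomes a product in which the $j$-th renormalization contributes $O(q)$ factors, including the changes of chart. Each of these is within $L^{Cb}\|(\mathcal R^jX)^\perp\|_r$ of $G$. By Proposition 2, the sum of all these distances tends to zero with $\|X\|_r$. Since $G$ consists of isometries, (c) follows. ∎

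## 5. Robust transitivity on the torus

From now on only the statement of Theorem 2 is used.

### 5.1. The diffeomorphism

Let $V^-\subset\mathbb V$ be the kernel of the multiplication $a\otimes b\mapsto ab$, and let $V^+=\mathbf i\otimes\mathbb H$. For $\gamma\in G$ we have $\gamma V^+=a\otimes\mathbb H$ with $a\neq0$. Hence
$$\mathbb V=V^-\oplus\gamma V^+\qquad\text{for all }\gamma\in G.\tag{7}$$

Let $d\ge n+13$, and let $T$ be a hyperbolic automorphism of $\mathbb T^d$ with $\dim E^u=4$. For instance, take the product of three cat maps and the companion matrix of a Pisot unit. Passing to a power, we may assume that $T$ has distinct fixed points $o_1,\dots,o_{d-1}$, preserves the orientations of $E^s$ and $E^u$, and contracts and expands them by at least $100$.

Use coordinates $(s,p,v^-)\in\mathbb R^{d-n-12}\times\mathbb R^n\times V^-$ on $E^s$, and $v^+\in V^+$ on $E^u$. Put $v=v^-+v^+$ and
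$$\mathcal C_\theta=\{|(ds,dp,dv^-)|\le\theta\,|dv^+|\}.$$
By (7) and compactness, there are a small $\theta$ and a large $\Theta$ such that $G\,\mathcal C_{2\theta}\subset\mathcal C_{\Theta/2}$. Choose constants $\Theta\ll\mu\ll\lambda\ll\kappa$.

We deform $T$ in tiny balls around the $o_j$. Following a path of block diagonal hyperbolic matrices, slowly in the logarithm of the radius, we can prescribe the linear germ at $o_j$. This keeps the cone $\mathcal C_\theta$ strictly invariant.

For $j\ne d-4$, we make the $j$-th and $(j+1)$-th eigenvalues at $o_j$ non-real and conjugate, with a modulus different from all the others. At $o_{d-4}$ we prescribe
$$T_0(s,p,v^-,v^+)=(s/\kappa,\ p/\kappa,\ v^-/\kappa,\ \mu\lambda v^+).$$
Inside this last linear region we insert a reduced copy of the following compactly supported modification of $T_0$.

First we modify the components $v^-$ and $p$, obtaining a map $f_1$ equal to
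$$(s/\kappa,\ \varphi(p),\ \lambda v^-,\ \mu\lambda v^+)\qquad\text{on }\{|s|\le2,\ p\in4\mathbb B,\ |v|\le1\}.$$
For $v^-$, interpolate between $v^-/\kappa$ and a radial diffeomorphism equal to $\lambda v^-$ on a fixed ball, with a cutoff in $(s,p,v^+)$. The radial map can be chosen within $O(\lambda)$ of $v^-/\kappa$, with derivative $O(\lambda)$. Then treat $p$ in the same way, with factor $1$ in place of $\lambda$, and compose with a compactly supported isotopy from the identity to a map equal to $\varphi$ on $4\mathbb B$. Here the cutoff depends on $s$, on $v^+$, and on the new $v^-$ divided by $\lambda$.

These two components have derivative $O(\lambda)$, uniformly in $\mu$ and $\kappa$. So $Df_1\mathcal C_\Theta\subset\mathcal C_{\theta/2}$, and the Jacobian of $f_1$ along $E^s$ is less than $1/4$.

Next consider the boxes
$$\begin{aligned}\mathcal Q&=\{|s|\le1,\ p\in3\mathbb B,\ |v|\le\lambda^{-1}\},\\ \mathcal Q_1&=\{|s|\le\tfrac12,\ p\in2\mathbb B,\ |v|\le\lambda^{-2}\},\\ \mathcal Q_0&=\{|s|\le\tfrac14,\ p\in\mathbb B,\ |v|\le\lambda^{-3}\}.\end{aligned}$$
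Let $\chi_1,\chi_0$ be fixed cutoff functions of $(s,p,\log|v|/\log\lambda)$. The first is supported in $\mathcal Q$ and equals $1$ on $\mathcal Q_1$. The second is supported in $\mathcal Q_1$ and equals $1$ near $\mathcal Q_0$. Let $A_\tau$ be a homotopy in $G$ from the identity to $A$. We precompose $f_1$ with
$$v\mapsto\operatorname{diag}(1,\mu^{-\chi_1})\,A_{\chi_0}(p)\,v .$$
For large $\lambda$ this is a local diffeomorphism equal to the identity outside $\mathcal Q$, hence a diffeomorphism.

Let $f$ now denote the resulting diffeomorphism of $\mathbb T^d$. On $\mathcal Q$,
$$\lambda^{-1}Df=0\oplus\operatorname{diag}(1,\mu^{1-\chi_1})A_{\chi_0}(p)+O(1/\log\lambda).\tag{8}$$
Near $\mathcal Q_0$ we have $f(s,p,v)=(s/\kappa,\varphi(p),\lambda A(p)v)$.

### 5.2. Cone-fields

**Lemma 5.** *If $g$ is $C^{r+2}$-close to $f$, then $Dg^m\mathcal C_\theta\subset\mathcal C_\Theta$ at every point and for every $m\ge0$. Moreover, $g$ has no dominated splitting.*

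*Proof.* We first study the segments in $\mathcal Q_0$. Extend $(\varphi,A)$ from $4\mathbb B$ to the sphere $S^n$. Using a cutoff, extend $g|_{\mathcal Q_0}$ to a small perturbation of $(s/\kappa,\varphi(p),\lambda A(p)v)$.

For large $\lambda$, the sphere $\{s=0,\ v=0\}$ is $(r+2)$-normally hyperbolic. By the persistence theorem and the $C^r$ section theorem of [HPS], the perturbation has an invariant sphere with an unstable bundle, both $C^r$-close to the unperturbed ones. In the coordinates $p$ and $dv$, the dynamics on the sphere and the normalized unstable cocycle form a pair $(\tilde\varphi,\tilde A)$ as in Theorem 2.

A segment $w_0,\dots,w_m$ in $\mathcal Q_0$ stays within $O(2^{-j}+2^{j-m})$ of an orbit on this sphere, namely the one through the projection of its middle point. The iterates of a vector with $|(ds,dp)|\le|dv|$ approach the unstable bundle at the same rate. So, up to scalars, $dv$ evolves by the cocycle $\tilde A$ with errors $O(2^{-j}+2^{j-m})$.

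Apply (c) to the middle part of the segment, and (8) to a fixed number of iterates at each end. In $\mathcal Q_0$ the error in (8) is $O(1/\lambda)$. We find that the final direction of $dv$ is as close as we wish to the image of the initial direction under an element of $G$.

Now consider a segment in $\mathcal Q$. By (a), the contraction of $s$ and the expansion of $v$, its points in $\mathcal Q_1$ are consecutive. So are its points in $\mathcal Q_0$, and at most five points lie outside $\mathcal Q_0$. Outside $\mathcal Q_1$, the main term of (8) is diagonal and does not widen any cone. Inside $\mathcal Q_1$, it acts on $dv$ by an element of $G$.

Therefore a vector of $\mathcal C_\theta$ stays in $\mathcal C_\Theta$ along the segment, wherever the segment starts. At the first point outside $\mathcal Q$ we have $f=f_1$, and the vector is sent back into $\mathcal C_\theta$. Elsewhere $\mathcal C_\theta$ is invariant. This proves the first assertion.

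The continuations of the $o_j$ exclude a dominated splitting $E\oplus F$ with $\dim F\ne4$. Along the orbit given by (b), the twelve largest singular values of $Dg^m$ have bounded ratios, by (c). This excludes $\dim F=4$. ∎

### 5.3. Transitivity

*Proof of Theorem 1.* We show that every $g$ as in Lemma 5 is topologically mixing. Fix $\varrho>0$, small compared with the distances between the lifts of the $o_j$. A *$u$-disc* is a graph of slope at most $1$ over a ball of radius $\varrho/4$ in $E^u$. Define *$s$-discs* in the same way.

The linear foliations are minimal. So there is $m_0$ such that the image under $T^{m_0}$ of any $u$-disc crosses any $s$-disc, and by a degree argument this persists for $C^0$-close maps. We take the deformation balls so small that it holds for $g$, and that $g$ is within $\varrho/100$ of $T$.

Lift $g$ to $\mathbb R^d$, and let $\pi^s,\pi^u$ be the linear projections. By Lemma 5, $Dg^mE^u$ is transverse to $E^s$. So $\pi^ug^m$ is a local diffeomorphism on each translate of $E^u$, and $\pi^sg^{-m}$ is one on each translate of $E^s$. Both are at bounded distance from linear isomorphisms, so they are diffeomorphisms.

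Along an orbit, let $J_j$ be the Jacobian of $Dg$ on $Dg^jE^u$, measured through $\pi^u$. Then
$$J_j\ge2\qquad\text{and}\qquad|\det Dg|\le J_j/2 .$$
In $\mathcal Q$ this follows from (8), Lemma 5 and the choice of $\kappa$. Where $f=f_1$ it follows from the bound on the Jacobian along $E^s$, and elsewhere it is clear.

The Jacobian of $\pi^ug^m$ is $\prod J_j$. That of $\pi^sg^{-m}$ is $\prod(J_j/|\det Dg|)$, taken along the corresponding orbit. Both are at least $2^m$. So the images of any open piece of an unstable or stable plane under these two diffeomorphisms have diameters tending to infinity.

Let $\mathcal U$ be a non-empty open set, and let $\Delta\subset\mathcal U$ be a disc parallel to $E^u$. For large $m$, the set $g^m\Delta$ has $\pi^s$-diameter less than $\varrho$, and it contains an arc of $\pi^u$-diameter $20\varrho$. Such an arc has a subarc of $\pi^u$-diameter $\varrho$ at distance at least $\varrho$ from the lifts of the $o_j$. The image of the subarc again contains an arc of $\pi^u$-diameter $20\varrho$.

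By induction, some point of $\Delta$ has a forward orbit that eventually stays $\varrho$-away from the $o_j$. Near that part of the orbit, $g$ is $C^1$-close to $T$. Since the iterates of $\Delta$ are tangent to $\mathcal C_\Theta$, the set $g^m\mathcal U$ contains a $u$-disc for all large $m$.

By Lemma 5, the planes $Dg^{-m}E^s$ meet $\mathcal C_\theta$ only at zero. So the same argument applies to $g^{-1}$. For any non-empty open set $\mathcal V$, the set $g^{-m}\mathcal V$ contains an $s$-disc for all large $m$. By the choice of $m_0$, we get $g^m\mathcal U\cap\mathcal V\ne\emptyset$ for all large $m$.

The map $f$ is smooth. Theorem 1 follows, with $d_0=n+13$ and $r_0=r+2$. ∎
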